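\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\er{\mathbb R}
\def\rn{\mathbb R^n}
\def\haus{\mathcal H}
\def\eps{\varepsilon}
\def\loc{\mathrm{loc}}
\def\id{\operatorname{id}}
\def\dist{\operatorname{dist}}

\title[Partial regularity in second-gradient Elasticity]{Partial regularity of minimizers in second-gradient Nonlinear Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 2$, $q>\max\{n-2,\frac n2\}$ and $a>0$. We show that every minimizer of an energy like $\int_\Omega(|D^2f|^q+J_f^{-a})$ with clamped boundary values is a $C^{1,\alpha}$ diffeomorphism and solves the equilibrium equations outside a relatively closed set of zero $\haus^{n-\frac{aq}{a+q}}$ measure. This includes the quadratic case $q=2$ in dimension three, where the minimizer is smooth outside this set. The proof rests on a new way to cut off a $W^{2,q}$ mapping while keeping its Jacobian positive.
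\end{abstract}

\maketitle

\section{Introduction}

This paper concerns minimizers in second-gradient Nonlinear Elasticity. We want to know whether they are regular and whether they satisfy the equilibrium equations. Let $\Omega\subset\rn$ be a bounded domain and for $f:\Omega\to\rn$ consider the energy
$$
E(f):=\int_\Omega\bigl(W(Df(x))+\Psi(D^2f(x))\bigr)\,dx ,
$$
which goes back to Toupin \cite{T}. We assume that $W:\er^{n\times n}\to[1,\infty]$ is continuous, infinite on $\{\det A\leq0\}$, and finite and $C^1$ on $\{\det A>0\}$. The function $\Psi$ is convex and $C^1$, and for some $a>0$ and $q>1$
\begin{equation}\label{assume}
W(A)\geq\frac1{|\det A|^a}\quad\text{ and }\quad\lim_{|\xi|\to\infty}\frac{\Psi(\xi)}{|\xi|^q}=1 .
\end{equation}
Here $|\xi|$ may be any norm given by an inner product. Finally, for each compact set $\mathcal K\subset\{\det>0\}$ we require that
\begin{equation}\label{mult}
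W(B_1AB_2)\leq C_{\mathcal K}W(A)\quad\text{ for all }A\in\er^{n\times n}\text{ and }B_1,B_2\in\mathcal K .
\end{equation}
An example is $W(A)=1+|A|^{p_1}+|\operatorname{cof}A|^{p_2}+(\det A)^{-a}$. No convexity of $W$ is needed.

The boundary values are given by a mapping $f_0\in W^{2,q}_{\loc}(\rn,\rn)$ which satisfies $W(Df_0)\in L^1_{\loc}$ and is affine outside some ball. By \cite{Pa}, every smooth sense-preserving embedding of an open ball containing $\overline\Omega$ agrees on $\Omega$ with such an $f_0$. The direct method gives a minimizer of $E$ in $f_0+W^{2,q}_0(\Omega,\rn)$, and we prove the following about it.

\begin{thm}\label{main}
Let $n\geq2$, $q>\max\{n-2,\frac n2\}$, $a>0$ and $d=n-\frac{aq}{a+q}$. Let $f$ minimize $E$ in $f_0+W^{2,q}_0(\Omega,\rn)$. Then there are $\alpha>0$ and a relatively closed set $\Sigma\subset\Omega$ with $\haus^d(\Sigma)=0$ (and $\Sigma=\emptyset$ if $d\leq0$) such that on $\Omega\setminus\Sigma$ the mapping $f$ is injective, belongs to $C^{1,\alpha}_{\loc}$ and satisfies $J_f>0$. Moreover,
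\begin{equation}\label{EL}
\int_\Omega\bigl(DW(Df)\cdot D\varphi+D\Psi(D^2f)\cdot D^2\varphi\bigr)\,dx=0\quad\text{ for all }\varphi\in C_c^\infty(\Omega\setminus\Sigma,\rn).
\end{equation}
If $n\leq 3$, $\Psi(\xi)=|\xi|^2$ and $W$ is smooth on $\{\det A>0\}$, then $f\in C^\infty(\Omega\setminus\Sigma,\rn)$.
\end{thm}

Healey and Kr\"omer \cite{HK} obtained the equilibrium equations for $(1-\frac nq)a\geq n$, which is exactly the case $d\leq 0$. There every mapping of finite energy has a continuous and positive Jacobian. Their condition forces $q>n$, so it rules out energies that are quadratic in $D^2f$. Injectivity under weaker conditions was proved by Campbell, Hencl, Menovschikov and Schwarzacher \cite{CHMS}, and Hencl and Mohanta \cite{HM} found the sharp planar condition $(1-\frac1q)a\geq1$. These results apply to all mappings of finite energy, for which the set $\{J_f=0\}$ can be dense (see \cite[Section 5]{CHMS}). It is asked in \cite[Section 1]{CHMS} whether minimizers behave better.

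Theorem \ref{main} shows that they do. For $q>n$ it follows at once from \cite[Theorem 1.3]{CHMS} and the continuity of $Df$, so its content is the range $q\leq n$, where we know of no earlier result of this kind. It covers all $q>1$ in the plane and all $q>\frac32$ in $\er^3$. For $n=3$ and $q=2$ we get $d=1+\frac4{a+2}$. The condition of \cite{HM} says that $d\leq n-1$, and then $\Omega\setminus\Sigma$ is connected. Singular energies of maps which are not required to be gradients were treated in \cite{EKT}, and the corresponding questions for first order models are discussed in \cite{B2}. We do not know whether $\Sigma$ can be nonempty, or whether \eqref{EL} holds across $\Sigma$.

The obstacle in the proof is that the usual comparison mappings violate $J_f>0$ and thus have infinite energy. Our main tool is a cut-off which avoids this. We denote by $f_\ell$ the convolution of $f$ with a fixed radial mollifier of radius $\ell$ and we set
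$$
e(f):=|D^2f|^q+W(Df),\qquad P_r(x):=r^{-n}\bigl(1+\tfrac{|x|}r\bigr)^{-n-1},
$$
$$
\Phi(x,r):=r^q\,\bigl(e(f)*P_r\bigr)(x),\qquad \omega(x,r):=\Bigl(r^{q-n}\int_{B(x,r)}|D^2f|^q\Bigr)^{\frac1q}.
$$
We call a point $x$ \emph{$(K,r)$-good} if for every positive $R\geq r$
$$
\omega(x,R)\leq K\quad\text{ and }\quad \tfrac RK\leq|f(y)-f(x)|\leq KR\ \text{ whenever }|y-x|=R .
$$
Cubes have sides parallel to the axes and $\dist$ always refers to the maximum norm.

\begin{thm}\label{technical}
Let $\max\{n-2,\frac n2\}<q\leq n$ and $K\geq1$. There is $C=C(n,q,W,K)$, and for each $\lambda\in(0,\frac1{40n})$ there is $\eps>0$, with the following property. Let $f\in W^{2,q}_{\loc}(\rn,\rn)$, let $x_0$ be $(K,r)$-good and let $\Phi(x_0,r)\leq\eps$. Let $Q$ be a cube centered at $x_0$ with side between $\frac r{2n}$ and $\frac rn$, and set $\ell=\lambda r$ and $L=\{x:\dist(x,\partial Q)\leq5\ell\}$. Then there is $g\in W^{2,q}_{\loc}(\rn,\rn)$ such that
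$$
g=f_\ell\text{ in }Q\setminus L,\qquad g=f\text{ outside }Q\cup L\qquad\text{and}\qquad\int_Le(g)\leq C\int_Le(f)*P_\ell .
$$
\end{thm}

This plays the role of the lemma of Luckhaus \cite{L}, and Theorem \ref{main} follows from it by a blow-up argument in the spirit of \cite{E,L}. For $q>n-1$ Theorem \ref{technical} is easy, since $Df$ is almost constant on a suitable hypersurface. For $q\leq n-1$, and in particular for $n=3$ and $q=2$, the Jacobian may degenerate along thin tubes of arbitrarily small energy which cross all the available hypersurfaces. We are not able to smooth $f$ inside such a tube.

We instead make the tubes end. If $f$ is smooth near the boundary of an $(n-1)$-dimensional face, we lift it to the infinite cyclic covering of the complement of this boundary. Then we pack half of the sheets, with geometrically decreasing sizes, into a pyramid over the face. Each sheet carries a copy of the whole mapping $f$, which is why we need $f$ on all of $\rn$ and hence clamped boundary values. Only compositions with diffeomorphisms are used, so the Jacobian stays positive. To make $f$ smooth near the boundary of the face we repeat the construction at a scale smaller by a factor $\delta$, and so on. Each repetition sees a fraction $C\delta^2$ of the energy and multiplies it by $C/\delta$, and so the process converges. The ideas of lifting to a covering and of infinite repetition come from geometric topology, see Kirby \cite{Ki}, Edwards and Kirby \cite{EK} and Mazur \cite{Ma}. The averaging over grids goes back to Federer and Fleming \cite{FF}.

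\section{Proof of the Theorems}

Until the proof of Theorem \ref{main} we assume that $\frac n2<q\leq n$. Let $A_{x,R}$ be the average of $Df$ over $B(x,R)$. The Poincar\'e and Sobolev inequalities give
\begin{equation}\label{poinc}
|A_{x,R'}-A_{x,R}|+\frac1R\sup_{|y-x|\leq R}|f(y)-f(x)-A_{x,R}(y-x)|\leq C\omega(x,R)
\end{equation}
for $\frac R2\leq R'\leq R$. If $\Phi(x,r)$ is finite, then $J_f>0$ a.e. Hence, if $x$ is $(K,r)$-good and $\Phi(x,r)$ is small depending on $K$, then
\begin{equation}\label{nondeg}
|A_{x,r}|+|A_{x,r}^{-1}|\leq CK\quad\text{ and }\quad\det A_{x,r}>0 .
\end{equation}
On a ball or an annulus $B$ we have $W^{2,q}\subset L^\infty\cap W^{1,2q}$, and so the chain rule yields
\begin{equation}\label{comp}
\|\Xi\circ g_1-\Xi\circ g_2\|_{W^{2,q}(B)}\leq C\|g_1-g_2\|_{W^{2,q}(B)} .
\end{equation}
The same holds on a pyramid. Here $C$ depends on $B$, on a bound for $\|g_i\|_{W^{2,q}(B)}$, and on the $C^3$ norm of $\Xi$ in a neighbourhood of fixed size of the ranges of $g_1$ and $g_2$.

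For $t\geq1$ we set $W_t:=\min\{W,t\}$ and $e_t(g):=|D^2g|^q+W_t(Dg)$. Note that $W_t$ satisfies \eqref{mult} with the same constants as $W$.

\begin{lemma}\label{lm-good}
For each $K\geq1$ there are $M\geq2$ and $\eps_0>0$ such that the following holds. If $x$ is $(K,r)$-good, $|x'-x|\leq r$, $0<r'\leq r$ and
$$
\int_{r'}^{2Mr}\omega(x',R)\,\frac{dR}R\leq\eps_0 ,
$$
then $x'$ is $(K',r')$-good, where $K':=2^{n+3}K$.
\end{lemma}

\begin{proof}
By \eqref{poinc} we have $|f(x')-f(x)|\leq CKr$. Let $M$ be a large multiple of $K^2$. For $R\geq Mr$ and $|y-x'|=R$ we then get $\omega(x',R)\leq2^nK$ and
$$
\tfrac R{4K}\leq|f(y)-f(x')|\leq4KR .
$$
For $r'\leq R\leq Mr$ the assumption gives $\omega(x',R)\leq C\eps_0$, and by \eqref{poinc}
$$
|f(y)-f(x')-A_{x',Mr}(y-x')|\leq C\eps_0R\quad\text{ for }|y-x'|=R .
$$
Taking $R=Mr$ we see that the singular values of $A_{x',Mr}$ lie in $[\frac1{5K},5K]$ if $\eps_0$ is small. The same inequality now gives the claim for the remaining $R$.
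\end{proof}

The next lemma is the key step. By a \emph{face} we mean an $(n-1)$-dimensional face $F$ of a cube of side $\ell$. We denote its center by $x_F$ and its relative boundary by $\partial F$. The convex hull of $F$ and the center of the cube is called a \emph{pyramid over $F$}. Given $\delta>0$ we write
$$
N_F(s):=\{x:\dist(x,\partial F)<s\delta\ell\}\quad\text{ and }\quad E_F:=\ell^{n-q}\Phi(x_F,\ell).
$$

\begin{lemma}\label{lm-cap}
Let $\frac n2<q\leq n-1$ and $K\geq1$. There are $b=b(n)\geq5$ and $C_1=C_1(n,q,W,K)$, and for each sufficiently small $\delta>0$ there are $\eps_1>0$ and $C_\delta$, with the following property. Let $\Delta$ be a pyramid over a face $F$ of side $\ell$, let $x_F$ be $(K,\ell)$-good and let $\Phi(x_F,\ell)\leq\eps_1$. Assume that $G\in W^{2,q}_{\loc}(\rn,\rn)$ satisfies
$$
G=f_{\delta\ell}\text{ in }N_F(b),\quad G=f\text{ outside }N_F(4b)\quad\text{and}\quad\int_{N_F(4b)}|D^2G|^q\leq\eps_1\ell^{n-q}.
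$$
Then there is $\widehat G\in W^{2,q}(\Delta,\rn)$ which equals $G$ near $F$ and $f_{\delta\ell}$ near the lateral faces of $\Delta$, and for all $t\geq1$
\begin{equation}\label{cap}
\int_\Delta e_t(\widehat G)\leq\frac{C_1}\delta\int_{N_F(4b)}e_t(G)+C_\delta E_F .
\end{equation}
\end{lemma}

\begin{proof}
Constants $C$ and $c$ do not depend on $\delta$, constants $C_\delta$ may, and $\eps_1$ is chosen last. We estimate the two terms of $e_t$ separately. Thus, after scaling, rotation and translations, we may assume that $\ell=1$, $F=[-\frac12,\frac12]^{n-1}\times\{0\}$, $\Delta\subset\{x_n\geq0\}$ and $f(0)=0$. We write $N(s)=N_F(s)$ and
$$
\beta^q:=\int_{\rn}|D^2f|^qP_1\leq\eps_1,\qquad\vartheta^q:=\int_{N(4b)}|D^2G|^q\leq\eps_1 .
$$

\underline{Step 1: Normalization.} Let $\bar f(x)=A_{0,1}x$. By \eqref{poinc}
\begin{equation}\label{smooth}
\|f_\delta-\bar f\|_{C^3(B(0,2n))}+\|f_1-\bar f\|_{C^3(B(0,2n))}\leq C_\delta\beta .
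\end{equation}
Using a cut-off function and \eqref{nondeg} we find a sense-preserving diffeomorphism $H$ of $\rn$ which equals $f_\delta$ in $B(0,n)$ and $\bar f$ outside $B(0,2n)$, with $\|H-\bar f\|_{C^3}\leq C_\delta\beta$. The first three derivatives of $H$ and $H^{-1}$ are bounded by $C$. We set
$$
\widetilde G:=H^{-1}\circ G=\id+v+u,\quad\text{ where }v:=H^{-1}\circ f-\id .
$$
Then $\widetilde G=\id$ in $N(b)$ and $u=0$ outside $N(4b)\subset\{|x_n|<4b\delta\}$. From \eqref{comp} and the Poincar\'e inequality in the variable $x_n$ we get, for each fixed $R$,
\begin{equation}\label{uv}
\|v\|_{W^{2,q}(B(0,R))}\leq C_{\delta,R}\,\beta\quad\text{ and }\quad\sum_{i=0}^2\delta^{i-2}\|D^iu\|_{L^q}\leq C(\vartheta+\beta).
\end{equation}
We will construct a mapping $G^*$ on $\Delta$ which equals $\widetilde G$ near $F$ and the identity near the lateral faces, and satisfies
\begin{equation}\label{goal}
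\begin{aligned}
\|G^*-\id\|^q_{W^{2,q}(\Delta)}&\leq\frac C\delta\vartheta^q+C_\delta\beta^q,\\
\int_\Delta W_t(DG^*)&\leq\frac C\delta\int_{N(4b)}W_t(DG)+C_\delta\int_{\rn}W(Df)P_1 .
\end{aligned}
\end{equation}
By \eqref{comp} and \eqref{mult}, the mapping $\widehat G:=H\circ G^*$ then has the required properties.

\underline{Step 2: The point at infinity.} Let $m=n+2$ and $\iota(x)=x|x|^{-m-1}$. We regard $S=\rn\cup\{\infty\}$ as a smooth manifold with the chart $\iota$ at infinity, and we put $\widetilde G(\infty)=\infty$. As the origin is $(K,1)$-good, for $|x|\geq C$ we have
\begin{equation}\label{far}
\widetilde G(x)=A_{0,1}^{-1}f(x)\quad\text{ and }\quad c|x|\leq|\widetilde G(x)|\leq C|x| .
\end{equation}
For such scales let $\widetilde G_j(x)=2^{-j}\widetilde G(2^jx)$. By \eqref{poinc}
$$
\|\widetilde G_j-\id\|_{W^{2,q}(\{1<|x|<2\})}\leq C\min\bigl\{1,(j+1)\|D^2f\|_{L^q(B(0,2^{j+1}))}\bigr\}.
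$$
The map $\iota$ is homogeneous and takes $\{2^j<|x|<2^{j+1}\}$ to an annulus of radius about $2^{-jm}$. So by \eqref{comp} and scaling, on a fixed ball $B_0$ around the origin
\begin{equation}\label{infty}
\|\iota\circ\widetilde G\circ\iota^{-1}-\id\|^q_{W^{2,q}(B_0)}\leq C\sum_j\frac{(j+1)^q}{2^{jm(n-q)}}\int_{B(0,2^{j+1})}|D^2f|^q\leq C\beta^q .
\end{equation}
Here we used that $m(n-q)\geq n+2$ and that a point is removable for $W^{2,q}$. By \eqref{uv} and \eqref{infty}, $\widetilde G$ is uniformly as close to the identity of $S$ as we wish, provided $\eps_1$ is small.

\underline{Step 3: The covering.} The vector field $X_0(z)=\frac12(1-|z|^2)e_n+z_nz$ generates the $2\pi$-periodic group of M\"obius rotations around the sphere $\{z_n=0,\ |z|=1\}$. We move this sphere close to $\partial F$. Choose an even integer $p\leq C/\delta$ with $n^{1/p}\leq1+\delta$ and let $|z|_p=(\sum z_i^p)^{1/p}$. Let $\Theta$ be a diffeomorphism of $\rn$ which preserves each ray from the origin, is linear near the origin, equals $z|z|^{\frac1m-1}$ for large $|z|$, and
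$$
\Theta(z)=\Bigl(\frac12-3\delta\Bigr)\frac{|z|}{|z|_p}\,z\quad\text{ for }\tfrac12\leq|z|\leq2 .
$$
Interpolating along rays we can arrange that on $B(0,2)$ it is $C(n)$-bi-Lipschitz and $|D^i\Theta|\leq C(n,i)\delta^{1-i}$ for $i\geq 1$. It extends to a diffeomorphism of the standard sphere onto $S$. We set
$$
X:=\Theta_*X_0,\qquad D_i:=\Theta\bigl(\{z_n=0,\ |z|<1-i\delta\}\bigr)\subset F\quad\text{for }i=0,1,2,
$$
and we denote the relative boundary of $D_0$ by $\Gamma$. The distance of each point of $\Gamma$ from $\partial F$ lies in $[3\delta,4\delta]$. Let $\pi(y,\theta)$ be the flow of $X$ at time $\theta$ starting from $y$. Then
$$
\pi:D_0\times\er\to S\setminus\Gamma
$$
is a smooth covering, $2\pi$-periodic in $\theta$. We fix $b=b(n)\geq5$ so that $N(b)$ contains $F\setminus D_2$ and the closure of $\pi((D_0\setminus D_2)\times\er)$.

The mapping $\widetilde G$ is the identity in $N(b)$ and it is close to the identity elsewhere. Therefore it has a lift $G^\sharp$ to $D_0\times\er$, i.e. $\pi\circ G^\sharp=\widetilde G\circ\pi$, which is uniformly close to the identity. This lift commutes with the shift of $\theta$ by $2\pi$, it is the identity outside $D_2\times\er$, and it maps $D_1\times\er$ into itself.

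\underline{Step 4: Packing the sheets.} Let $o=\frac14e_n$, which is an interior point of $\Delta$. For a small $c=c(n)$ consider the vector field
$$
Z(x):=\psi\Bigl(\frac{x_n}{c\delta}\Bigr)X(x)+\Bigl(1-\psi\Bigl(\frac{x_n}{c\delta}\Bigr)\Bigr)\delta\,(o-x),
$$
where $\psi:\er\to[0,1]$ is smooth, $\psi=1$ on $(-\infty,1]$ and $\psi=0$ on $[2,\infty)$. Within a small fixed multiple of $\delta$ from $D_1$ we have $X_n\geq\delta/C$ and $|X|\leq CX_n$. The same is true for $\delta(o-x)$, and hence for $Z$, with $C$ independent of $c$. So for small $c$ each trajectory of $Z$ starting in $D_1$ crosses the layer $\{0\leq x_n\leq2c\delta\}$ in time less than $1$, and meanwhile it moves by less than $\delta$. Then it runs straight to $o$.

It follows that the flow of $Z$ defines a diffeomorphism $\Lambda$ of $D_1\times(-1,\infty)$ onto an open subset of $\rn$. The set $\Lambda(D_1\times[0,\infty))$ lies in $\Delta$ at a positive distance from the lateral faces. We have $\Lambda=\pi$ for $-1<\theta<\theta_0$ with some $\theta_0=\theta_0(\delta)>0$, and
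\begin{equation}\label{similar}
\Lambda(y,\theta+2\pi)-o=e^{-2\pi\delta}\bigl(\Lambda(y,\theta)-o\bigr)\quad\text{ for }\theta\geq1 .
\end{equation}
We define
$$
G^*:=\Lambda\circ G^\sharp\circ\Lambda^{-1}\ \text{ on }\Lambda(D_1\times[0,\infty))\quad\text{ and }\quad G^*:=\id\ \text{ elsewhere in }\Delta .
$$
Then $G^*=\widetilde G$ near $F$ if $\eps_1$ is small, and $G^*=\id$ near the lateral faces.

\underline{Step 5: Estimates.} Consider the sheets $\Delta_j=\Lambda(D_2\times[2\pi j,2\pi(j+1)])$ for $j\geq0$. Outside of them $G^*=\id$. By \eqref{similar}, for $j\geq1$ the mapping $G^*$ on $\Delta_j$ is conjugate to $G^*$ on $\Delta_1$ by a homothety with ratio $e^{-2\pi\delta(j-1)}$. We have
$$
\sum_{j\geq0}e^{-2\pi\delta(n-q)j}\leq\frac C\delta
$$
and the point $o$ is removable. So it is enough to prove \eqref{goal} on $\Delta_0\cup\Delta_1$ with $C$ in place of $C/\delta$. There we have locally $G^*=\Xi\circ\widetilde G\circ\Xi^{-1}$, where $\Xi$ is a branch of $\Lambda\circ\pi^{-1}$, and only a bounded number of branches occurs over each point. All branches are sense-preserving, since one of them is the identity.

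First consider the part lying over $N(5b)$. In the variables $(y,\delta\theta)$ the maps $\pi$ and $\Lambda$ are the flows of $X/\delta$ and $Z/\delta$ for a time at most $C\delta$. The trajectories in question stay within $C\delta$ of $\Gamma$. There the $i$-th derivatives of both fields are bounded by $C\delta^{-i}$ for $0\leq i\leq 4$, and on $D_1$ their last components are at least $1/C$. Hence we can cover $N(5b)\cap\pi(D_2\times\er)$ by balls $B$ of radius comparable to $\delta$, with bounded overlap, so that on $2B$ the branches $\Xi$ are $C$-bi-Lipschitz and $|D^i\Xi|\leq C\delta^{1-i}$ for $1\leq i\leq3$. For small $\eps_1$ we may apply \eqref{comp} at the scale $\delta$, and we obtain
$$
\|G^*-\id\|_{W^{2,q}(\Xi(B)\cap\Delta)}\leq C\sum_{i=0}^2\delta^{i-2}\|D^i(u+v)\|_{L^q(B)} .
$$
By \eqref{uv} the $q$-th powers add up to at most $C\vartheta^q+C_\delta\beta^q$. By \eqref{mult} the integral of $W_t(DG^*)$ over this part is at most $C\int_{N(5b)}W_t(DG)$. Recall that $G=f$ outside $N(4b)$.

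Now consider the part lying over $S\setminus N(5b)$. We cover this compact set by finitely many coordinate balls disjoint from $N(4b)$, so that $u=0$ on them. Then \eqref{comp}, \eqref{uv} and \eqref{infty} bound the $W^{2,q}$ norm of $G^*-\id$ on this part by $C_\delta\beta$. Moreover, the matrices $(1+|x|)^{m+1}D\Xi(x)$ stay in a compact subset of $\{\det>0\}$ depending on $\delta$. From \eqref{far} and \eqref{mult} we get
$$
W_t\bigl(DG^*(\Xi(x))\bigr)J_\Xi(x)\leq C_\delta W(Df(x))(1+|x|)^{-n(m+1)} .
$$
This proves \eqref{goal}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{technical}}]
Set $I:=\int_Le(f)*P_\ell$. Then $\ell^{q-n}I\leq C_\lambda\eps$, and the integral of $e(f)$ over the $\ell$-neighbourhood of $L$ is at most $CI$. In particular $|L|\leq CI$.

\underline{Step 1: The case $q>n-1$.} By the weak type estimate for the one-dimensional maximal function there is a cube $Q'$ centered at $x_0$, with boundary within $\ell$ of $\partial Q$, such that
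$$
\int_{\{\dist(x,\partial Q')\leq s\}}|D^2f|^q\leq C\frac s\ell I\quad\text{ for all }0<s\leq4\ell .
$$
Let $s_j=2^{-j}\ell$ and take a smooth partition of unity $\{\chi_j\}_{j\geq0}$ in the interior of $Q'$ with $|D^i\chi_j|\leq Cs_j^{-i}$. We require that $\dist(x,\partial Q')\geq s_j/2$ on the support of $\chi_j$ and, for $j\geq1$, that $\dist(x,\partial Q')\leq2s_j$ there. Put $g=\sum_j\chi_jf_{s_j}$ in $Q'$ and $g=f$ elsewhere. The Poincar\'e inequality shows that $g-f\in W^{2,q}_0(Q',\rn)$ and $\int_L|D^2g|^q\leq CI$.

If $\dist(x,\partial Q')\leq R\leq\ell$, then $\omega(x,R)^q\leq CR^{q-n+1}I/\ell$. Summing \eqref{poinc} over dyadic radii we get $|Dg-A_{x_0,r}|\leq C_\lambda\eps^{1/q}$ in $Q'$. Hence $W(Dg)\leq C$ in $Q'$ by \eqref{nondeg}, and the theorem follows in this case.

\underline{Step 2: Choice of grids.} From now on $q\leq n-1$. We use Lemma \ref{lm-cap} with the constant $K'$ of Lemma \ref{lm-good} in place of $K$. Let $C_2$ be a sufficiently large multiple of $1+C_1$, the factor depending only on $n$, and let $\kappa:=2n^2(8b\delta)^2$. As $n-q<2$, we can fix $\delta$ so small that
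\begin{equation}\label{delta}
8b\delta\leq1,\qquad\kappa\leq\tfrac12\delta^{n-q}\qquad\text{and}\qquad\frac{C_2}\delta\,\kappa\leq\tfrac12 .
\end{equation}
Let $\ell_k=\delta^k\ell$ and $f^k=f_{\ell_k}$. Let $\mathcal G_k$ be the grid of closed cubes of side $\ell_k$ with vertices in $z_k+\ell_k\mathbb Z^n$, and let $S_k$ be its $(n-2)$-dimensional skeleton. We set
$$
L_0:=L,\quad L_{k+1}:=\{x\in L_k:\dist(x,S_k)\leq4b\ell_{k+1}\}\quad\text{and}\quad I_k:=\int_{L_k}e(f)*P_{\ell_k}.
$$
Choose $z_k\in[0,\ell_k)^n$ independently and uniformly. A given $x\in L$ belongs to $L_k$ with probability at most $(\kappa/2)^k$. Furthermore $\mathbf 1_L*P_{\ell_k}\leq C\,\mathbf 1_L*P_\ell$, because the right-hand side is bounded below within distance $\ell$ of $L$, and $P_{\ell_k}(x)\leq CP_\ell(x)$ for $|x|\geq\ell$. Thus the expectation of $\sum_k\kappa^{-k}I_k$ is at most $CI$, and we can fix the grids so that
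\begin{equation}\label{Ik}
I_k\leq C\kappa^kI\quad\text{ for all }k\geq0 .
\end{equation}

For $T\subset S_k$ let $T^+$ be the union of the cubes of $\mathcal G_{k+1}$ whose distance from $T$ is at most $3b\ell_{k+1}$. For a finite union $U$ of cubes of $\mathcal G_k$ let $T_U$ be the union of $\partial F$ over all faces $F\subset\partial U$. We define \emph{sets of level $k$} by induction. The only set of level $0$ is the union $U_0$ of the cubes of $\mathcal G_0$ which meet $Q$. If $U$ has level $k$, then $T_U^+$ and all $(\partial F)^+$ with $F\subset\partial U$ have level $k+1$. Let $\mathcal F_k$ be the finite family of faces of $\mathcal G_k$ which lie in the boundary of some set of level $k$.

By induction, $L_k$ contains the $4\ell_k$-neighbourhood of the boundary of each set of level $k$. If $F\in\mathcal F_k$ and $j\leq k$, then $x_F$ lies within $\ell_j$ of the boundary of a set of level $j$, and so $B(x_F,\ell_j)\subset L_j$. On this ball the values of $e(f)*P_{\ell_j}$ are comparable to each other. Hence \eqref{Ik} and \eqref{delta} give
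\begin{equation}\label{faces}
\sum_{F\in\mathcal F_k}E_F\leq C\kappa^kI\quad\text{ and }\quad\Phi(x_F,\ell_j)\leq C\ell_j^{q-n}I_j\leq C_\lambda2^{-j}\eps .
\end{equation}
We have $\omega(x_F,R)^q\leq C_\delta\Phi(x_F,\ell_j)$ for $\ell_{j+1}\leq R\leq\ell_j$, and $\omega(x_F,R)^q\leq C_{\lambda,K}\,\eps$ for $\ell\leq R\leq 2Mr$. So for small $\eps$, Lemma \ref{lm-good} shows that $x_F$ is $(K',\ell_k)$-good for every $k$ and every $F\in\mathcal F_k$. We also have $\Phi(x_F,\ell_k)\leq\eps_1$.

\underline{Step 3: The construction.} Fix a large integer $k_*$. By downward induction on $k\leq k_*$ we assign to each set $U$ of level $k$ a mapping $g_U\in W^{2,q}_{\loc}(\rn,\rn)$ such that
\begin{enumerate}
\item[(a)] $g_U(x)=f^k(x)$ if $x\in U$ and $\dist(x,\partial U)\geq\ell_k$;
\item[(b)] $g_U(x)$ depends on $U$ only through those cubes of $U$ whose distance from $x$ is at most $\ell_k$, and $g_U(x)=f(x)$ if there are none.
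\end{enumerate}
Let $\chi_U$ be the mollification with radius $\ell_k/4$ of the characteristic function of the set $\{x\in U:\dist(x,\partial U)\geq\frac34\ell_k\}$. For $k=k_*$ we put $g_U=f+\chi_U(f^k-f)$. This mapping may have negative Jacobian, which is why we work with $W_t$.

Let $k<k_*$. For $F\in\mathcal F_k$ set $G_F:=g_{(\partial F)^+}$. By (a) and (b), $G_F=f^{k+1}$ in $N_F(b)$ and $G_F=f$ outside $N_F(4b)$. The remaining assumption of Lemma \ref{lm-cap} is verified in Step 4, using only the levels above $k$. The lemma gives a mapping $\widehat G_F$ on each of the two pyramids over $F$, and we fix these independently of $U$. We define
$$
g_U:=\begin{cases}
g_{T_U^+}&\text{outside }U,\\
\widehat G_F&\text{in the pyramid over }F\subset\partial U\text{ which lies in }U,\\
f^{k+1}+\chi_U(f^k-f^{k+1})&\text{in the rest of }U.
\end{cases}
$$
Properties (a) and (b) are clear, and we check that the pieces fit. The pyramids have disjoint interiors and $\chi_U=0$ on them, so the pieces match along the lateral faces. Next, let $y$ be within $3\ell_{k+1}$ of a face $F\subset\partial U$ and within $3b\ell_{k+1}$ of $S_k$. Two coordinates of $y$ are then within $3b\ell_{k+1}$ of grid values, and at least one of them is tangent to $F$. Thus $\dist(y,\partial F)\leq3b\ell_{k+1}$. It follows that $T_U^+$ and $(\partial F)^+$ consist of the same cubes near $F$, and by (b) we have $g_{T_U^+}=G_F$ in a neighbourhood of $F$. So the pieces match along $F$ as well. Near $\partial F$ they all equal $f^{k+1}$.

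\underline{Step 4: The energy.} Fix $t\geq1$ and for $U$ of level $k$ denote
$$
\mathcal E(U):=\int_{\{\dist(x,\partial U)\leq\ell_k\}}e_t(g_U).
$$
For $k=k_*$ the Poincar\'e inequality and $W_t\leq t$ give $\mathcal E(U)\leq\sum_{F\subset\partial U}m_F$, where $m_F:=CtE_F$.

Let $k<k_*$ and $F\in\mathcal F_k$. By \eqref{smooth} and \eqref{nondeg}, each of the mappings $f$, $f^{k+1}$ and $f^{k+1}+\chi_U(f^k-f^{k+1})$ has energy at most $C_\delta E_F$ in the $\ell_k$-neighbourhood of $F$. Let $m_F$ be the sum of $3C_\delta E_F$ and the integrals of $e_t(\widehat G_F)$ over the two pyramids. Then
$$
\mathcal E(U)\leq\sum_{F\subset\partial U}m_F+\mathcal E(T_U^+).
$$
Let $\nu_k$ be the sum of the point masses $m_F$ placed at $x_F$, over all $F\in\mathcal F_j$ with $k\leq j\leq k_*$. Iterating the last inequality we get $\mathcal E(U)\leq\nu_k(\{\dist(x,\partial U)\leq\ell_k\})$. Applied to the set $(\partial F)^+$ of level $k+1$ this gives
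\begin{equation}\label{GF}
\int_{N_F(4b)}e_t(G_F)\leq\nu_{k+1}\bigl(\{\dist(x,F)\leq\ell_k\}\bigr)+C_\delta E_F\quad\text{ for }F\in\mathcal F_k .
\end{equation}
The overlap of these neighbourhoods of the faces is bounded in terms of $n$. Hence \eqref{cap}, \eqref{GF} and \eqref{faces} yield
$$
\nu_k(\rn)\leq\frac{C_2}\delta\nu_{k+1}(\rn)+C_\delta\kappa^kI\quad\text{ and }\quad\nu_{k_*}(\rn)\leq Ct\kappa^{k_*}I .
$$
By \eqref{delta} we conclude that
\begin{equation}\label{nu}
\nu_k(\rn)\leq C_\delta\bigl(1+2^{k-k_*}t\bigr)\kappa^kI ,
\end{equation}
with a constant independent of $k$, $k_*$ and $t$. Now use \eqref{GF} and \eqref{nu} at the level $k+1$ with $t=1$. Together with \eqref{delta} and \eqref{faces} they show that
$$
\ell_k^{q-n}\int_{N_F(4b)}|D^2G_F|^q\leq C_\delta2^{-k}\ell^{q-n}I\leq\eps_1
$$
for small $\eps$. This is the assumption needed in Step 3, so the induction is complete.

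\underline{Step 5: The limit.} The mappings $g_{U_0}$ equal $f_\ell$ in $Q\setminus L$ and $f$ outside $Q\cup L$. By \eqref{nu} with $t=1$ they stay bounded in $W^{2,q}_{\loc}$ as $k_*\to\infty$. A subsequence converges weakly to some $g$, and its gradients converge a.e. For fixed $t$, lower semicontinuity and \eqref{nu} give $\int_Le_t(g)\leq C_\delta I$. It remains to let $t\to\infty$ and to recall that $\delta$ does not depend on $\lambda$.
\end{proof}

For the blow-up we need a standard difference quotient estimate. It works in the same range of exponents as Theorem \ref{technical}.

\begin{lemma}\label{lm-limit}
Let $\max\{n-2,\frac n2\}<q\leq n$. There is $s>n$ such that each $v\in W^{2,q}(B(0,1),\rn)$ which minimizes $\int|D^2v|^q$ with respect to smooth compactly supported variations satisfies
$$
\|D^2v\|_{L^s(B(0,1/4))}\leq C\|D^2v\|_{L^q(B(0,1))}.
$$
\end{lemma}

\begin{proof}
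After subtracting an affine map we may assume that $\|D^2v\|_{L^q}=1$ and $\|v\|_{W^{2,q}}\leq C$. Let $\mathcal A=|D^2v|^{q-2}D^2v$ and $V=|D^2v|^{\frac{q-2}2}D^2v$, and write $\tau_hv=v(\cdot+h)-v$ for small $h\in\rn$. Let $\eta\in C_c^\infty(B(0,\frac34))$ satisfy $0\leq\eta\leq1$ and $\eta=1$ on $B(0,\frac12)$. We test the equation $\int\tau_h\mathcal A\cdot D^2\varphi=0$ with $\varphi=\eta^4\tau_hv$ and obtain
$$
\int\eta^4|\tau_hV|^2\leq C\int\eta^2|\tau_h\mathcal A|\bigl(|\tau_hv|+|\tau_hDv|\bigr).
$$
The last factor has $L^q$ norm at most $C|h|$. For $q\geq2$ we use
$$
|\tau_h\mathcal A|\leq C\bigl(|D^2v|+|D^2v(\cdot+h)|\bigr)^{\frac{q-2}2}|\tau_hV|,
$$
and for $q<2$ we use $|\tau_h\mathcal A|^{\frac q{q-1}}\leq C|\tau_hV|^2$. In both cases H\"older's inequality gives $\int\eta^4|\tau_hV|^2\leq C|h|^\sigma$ with $\sigma=\min\{2,q\}$. By the embedding of Nikol'skii spaces \cite{N}, this bounds $V$ in $L^p(B(0,\frac14))$ for every $p<\frac{2n}{n-\sigma}$. Thus $D^2v$ is bounded in $L^s$ for every $s<\frac{qn}{n-\sigma}$, and this number exceeds $n$ because $q+\sigma>n$.
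\end{proof}

From now on $f$ is the minimizer of Theorem \ref{main}, extended by $f_0$ to $\rn$.

\begin{lemma}\label{lm-decay}
Let $q\leq n$. There is $\tau\in(0,\frac14)$, and for each $K\geq1$ there are $\eps_2>0$ and $C_3$, such that
$$
\Phi(x,\tau r)\leq\tfrac12\Phi(x,r)+C_3r^q
$$
whenever $x$ is $(K,r)$-good, $B(x,r)\subset\Omega$ and $\Phi(x,r)\leq\eps_2$.
\end{lemma}

\begin{proof}
The number $\tau$ is fixed at the end. If the claim fails, there are $(K,r_i)$-good points $x_i$ with $B(x_i,r_i)\subset\Omega$ such that
\begin{equation}\label{contra}
\Phi_i:=\Phi(x_i,r_i)\to0\quad\text{ and }\quad\Phi(x_i,\tau r_i)>\tfrac12\Phi_i+i\,r_i^q .
\end{equation}
Since $\Phi(x_i,\tau r_i)\leq\tau^{q-n}\Phi_i$, we have $r_i^q/\Phi_i\to0$. We define
$$
v_i(y):=\frac{f(x_i+r_iy)-f(x_i)-r_iA_{x_i,r_i}y}{r_i\Phi_i^{1/q}},\qquad d\mu_i(y):=\frac{r_i^q}{\Phi_i}\,e(f)(x_i+r_iy)\,dy .
$$
Then $\int P_1\,d\mu_i=1$ and $\mu_i\geq|D^2v_i|^q\,dy$. Along a subsequence $v_i\rightharpoonup v$ in $W^{2,q}_{\loc}$, and $\mu_i$ converges locally weakly to a measure $\mu\geq|D^2v|^q\,dy$.

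Choose an open cube $Q$ centered at the origin, with side between $\frac1{2n}$ and $\frac1n$, such that $\mu(\partial Q)=0$. Let $\varphi\in C_c^\infty(Q,\rn)$ and let $\lambda$ be so small that $\varphi=0$ near $L=\{\dist(y,\partial Q)\leq5\lambda\}$. For large $i$, Theorem \ref{technical} applied to the cube $x_i+r_iQ$ gives a mapping $g_i$. We compare $f$ with
$$
g_i(x)+r_i\Phi_i^{1/q}\varphi\Bigl(\frac{x-x_i}{r_i}\Bigr).
$$
On $x_i+r_i(Q\setminus L)$ the gradient of this mapping is $A_{x_i,r_i}+o(1)$ uniformly, so $W$ is bounded there by \eqref{nondeg}. For each $\eta\in(0,1)$, minimality and \eqref{assume} give
$$
(1-\eta)\mu_i(Q)\leq(1+\eta)\int_{Q\setminus L}|D^2(v_i)_\lambda+D^2\varphi|^q+C\int\mathbf 1_L*P_\lambda\,d\mu_i+C_\eta\frac{r_i^q}{\Phi_i},
$$
where $C$ does not depend on $\lambda$. The function $\mathbf 1_L*P_\lambda$ is bounded by $C(n)$. At distance at least $\rho\geq10\lambda$ from $\partial Q$ it is bounded by $C_\rho\lambda P_1$. We let $i\to\infty$, then $\lambda\to0$, and finally $\rho,\eta\to0$. Using $\mu(\partial Q)=0$ we obtain
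$$
\int_Q|D^2v|^q\leq\mu(Q)\leq\int_Q|D^2v+D^2\varphi|^q .
$$
Hence $v$ is a minimizer in $Q$, and the choice $\varphi=0$ shows that $\mu=|D^2v|^q\,dy$ in $Q$.

By Lemma \ref{lm-limit} and H\"older's inequality, $\mu(B(0,R))\leq CR^{n-q+\gamma}$ for $R\leq\frac1{16n}$, where $\gamma=q(1-\frac ns)\in(0,q)$. For $|y|\geq\frac1{16n}$ we have $P_\tau(y)\leq C\tau P_1(y)$. Therefore
$$
\limsup_{i\to\infty}\frac{\Phi(x_i,\tau r_i)}{\Phi_i}=\limsup_{i\to\infty}\tau^q\int P_\tau\,d\mu_i\leq C\tau^\gamma ,
$$
with $C$ independent of $K$ and $\tau$. If $C\tau^\gamma<\frac12$, this contradicts \eqref{contra}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $x_0\in\Omega$ satisfy
\begin{equation}\label{density}
\lim_{r\to0+}r^{-d}\int_{B(x_0,r)}e(f)=0 .
\end{equation}
As $e(f)\in L^1_{\loc}$, this holds for $\haus^d$-a.e. point if $d>0$ (see \cite[Section 2.4.3]{EG}) and for every point if $d\leq0$. We show that $f$ is $C^{1,\alpha}$ with $J_f>0$ near $x_0$.

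Put $\gamma_0=\frac q{a+q}$, so that $q-n+d=q\gamma_0$ and $n-a\gamma_0=d$. By \eqref{density} we have $\omega(x_0,r)=o(r^{\gamma_0})$. So the averages $A_{x_0,r}$ converge to a matrix $A$, and the average of $|Df-A|$ over $B(x_0,r)$ is $o(r^{\gamma_0})$. If $\det A\leq0$, then for small $r$ we have $0<J_f\leq r^{\gamma_0}$ on at least half of $B(x_0,r)$. This gives $\int_{B(x_0,r)}J_f^{-a}\geq cr^d$, contrary to \eqref{density}. Hence $\det A>0$. By \eqref{poinc}, which is valid also for $q>n$, the mapping $f$ is differentiable at $x_0$ with derivative $A$. In particular $x_0$ is isolated in $f^{-1}(f(x_0))$.

We claim that a point $x$ which is isolated in $f^{-1}(f(x))$ is the only point of this set. This is the degree argument of Ball \cite{B1}. We have $f\in W^{1,p}_{\loc}$ for some $p>n$ and $J_f>0$ a.e. So for a bounded open set $V$ the degree $\deg(f,V,y)$ equals the number of preimages of $y$ in $V$ for a.e. $y\notin f(\partial V)$ (see \cite[Chapter 5]{FG}). Nonempty open sets have images of positive measure, and thus $\deg(f,V,y)\geq1$ for every $y\in f(V)\setminus f(\partial V)$. Suppose that $f(x)$ has another preimage. Taking for $V$ a small ball around $x$, and then the complement of its closure in a large ball $B$, we get $\deg(f,B,f(x))\geq2$. This is impossible because $f$ is affine near infinity.

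If $q>n$, then $f\in C^{1,1-\frac nq}_{\loc}$ and $J_f>0$ near $x_0$ by continuity. Let $q\leq n$. The point $x_0$ is $(K,0)$-good for some $K$. Indeed, we use differentiability at $x_0$ for small radii, the form of $f_0$ for large radii, and the claim together with compactness for the others. Since $\int_{B(x_0,R)}e(f)\leq C(R^d+R^n)$ for all $R>0$, we also have
$$
\Phi(x_0,r)\leq C(r^{q\gamma_0}+r^q)\to0\quad\text{ as }r\to0 .
$$
Take $K'$ from Lemma \ref{lm-good}, and take $\eps_2$ and $C_3$ from Lemma \ref{lm-decay} applied with $K'$. We assert that for small $r$
\begin{equation}\label{iter}
\Phi(x,\tau^kr)\leq2^{-k}\bigl(\Phi(x,r)+4C_3r^q\bigr)\quad\text{ for all }x\in B(x_0,r)\text{ and }k\geq0 .
\end{equation}
The bracket is at most $C\Phi(x_0,r)+4C_3r^q$, so it is as small as we wish. If \eqref{iter} holds up to the index $k$, then Lemma \ref{lm-good} shows that $x$ is $(K',\tau^kr)$-good. Lemma \ref{lm-decay} thus applies at the radii $r,\tau r,\dots,\tau^kr$, and as $\tau^q\leq\frac14$ it gives \eqref{iter} for $k+1$.

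From \eqref{iter} we get $\omega(x,R)\leq CR^\alpha$ for $x\in B(x_0,r)$ and $R\leq r$, where $\tau^{q\alpha}=\frac12$. By Morrey's lemma $Df\in C^{0,\alpha}$ near $x_0$, and $J_f>0$ near $x_0$ since $Df(x_0)=A$.

Let $\Omega\setminus\Sigma$ be the open set of all points of $\Omega$ near which $f$ is $C^{1,\alpha}$ with $J_f>0$. It contains every point satisfying \eqref{density}, which gives the size of $\Sigma$. By the inverse function theorem and the claim above, $f$ is injective on $\Omega\setminus\Sigma$. On a compact subset of $\Omega\setminus\Sigma$ the gradient stays in a compact subset of $\{\det>0\}$, and $|D\Psi(\xi)|\leq C(1+|\xi|^{q-1})$ by convexity. We can therefore differentiate $E(f+s\varphi)$ at $s=0$, and we obtain \eqref{EL}.

Finally let $\Psi(\xi)=|\xi|^2$ and let $W$ be smooth on $\{\det>0\}$. Then \eqref{EL} is a strongly elliptic system of order four with constant coefficients and with the right-hand side $\operatorname{div}DW(Df)$. By interior Schauder estimates, $f\in C^{k,\alpha}_{\loc}$ implies $f\in C^{k+2,\alpha}_{\loc}$ in $\Omega\setminus\Sigma$ for each $k\geq1$. Hence $f$ is smooth there.
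\end{proof}

\begin{thebibliography}{00}

\bibitem{B1}
J.M. Ball, Global invertibility of Sobolev functions and the interpenetration of matter, \textit{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{88} (1981), 315--328.

\bibitem{B2}
J.M. Ball, Some open problems in elasticity, in \textit{Geometry, Mechanics, and Dynamics}, Springer, New York, 2002, 3--59.

\bibitem{CHMS}
D. Campbell, S. Hencl, A. Menovschikov, S. Schwarzacher, \textit{Injectivity in second-gradient Nonlinear Elasticity}, arXiv 2204.05559.

\bibitem{EK}
R.D. Edwards, R.C. Kirby, Deformations of spaces of imbeddings, \textit{Ann. of Math.} \textbf{93} (1971), 63--88.

\bibitem{E}
L.C. Evans, Quasiconvexity and partial regularity in the calculus of variations, \textit{Arch. Rational Mech. Anal.} \textbf{95} (1986), 227--252.

\bibitem{EG}
L.C. Evans, R.F. Gariepy, \textit{Measure Theory and Fine Properties of Functions}, CRC Press, Boca Raton, 1992.

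\bibitem{EKT}
L.C. Evans, O. Kneuss, H. Tran, Partial regularity for minimizers of singular energy functionals, with application to liquid crystal models, \textit{Trans. Amer. Math. Soc.} \textbf{368} (2016), 3389--3413.

\bibitem{FF}
H. Federer, W.H. Fleming, Normal and integral currents, \textit{Ann. of Math.} \textbf{72} (1960), 458--520.

\bibitem{FG}
I. Fonseca, W. Gangbo, \textit{Degree Theory in Analysis and Applications}, Clarendon Press, Oxford, 1995.

\bibitem{HK}
T.J. Healey, S. Kr\"omer, Injective weak solutions in second-gradient nonlinear elasticity, \textit{ESAIM Control Optim. Calc. Var.} \textbf{15} (2009), 863--871.

\bibitem{HM}
S. Hencl, K. Mohanta, \textit{Note on injectivity in second-gradient Nonlinear Elasticity}, arXiv 2507.04938.

\bibitem{Ki}
R.C. Kirby, Stable homeomorphisms and the annulus conjecture, \textit{Ann. of Math.} \textbf{89} (1969), 575--582.

\bibitem{L}
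S. Luckhaus, Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold, \textit{Indiana Univ. Math. J.} \textbf{37} (1988), 349--367.

\bibitem{Ma}
B. Mazur, On embeddings of spheres, \textit{Bull. Amer. Math. Soc.} \textbf{65} (1959), 59--65.

\bibitem{N}
S.M. Nikol'skii, \textit{Approximation of Functions of Several Variables and Imbedding Theorems}, Springer, New York, 1975.

\bibitem{Pa}
R.S. Palais, Extending diffeomorphisms, \textit{Proc. Amer. Math. Soc.} \textbf{11} (1960), 274--277.

\bibitem{T}
R.A. Toupin, Elastic materials with couple-stresses, \textit{Arch. Rational Mech. Anal.} \textbf{11} (1962), 385--414.

\end{thebibliography}
\end{document}
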